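\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\outputs}{\mathsf{outputs}}
\newcommand{\tO}{\widetilde O}

\begin{document}

\title{Sorting Networks: from Few Outputs to Depth $29\log_2 n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that, for all sufficiently large $n$, there is a sorting network on $n$ inputs of depth at most $29\log_2 n$. The best previously known constant, from 1992, was $1830$. Our construction uses neither the Ajtai--Koml\'os--Szemer\'edi network nor its halvers. Its front end is a filter that has only $\exp(n^\delta)$ distinct Boolean outputs, for a small $\delta>0$. Its back end relies on nothing but the size of this set in order to sort it. The back end also lowers the best known depth for sorting almost all permutations from about $7.44\log_2 n$ to $(5.81+o(1))\log_2 n$.
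\end{abstract}

\section{Introduction}

A sorting network sorts $n$ values by a fixed sequence of compare-and-exchange operations, called comparators. Comparators on disjoint channels can work in parallel and form a layer. The two basic questions of the subject ask for the least number $t_n$ of layers and the least number $s_n$ of comparators that suffice. Knuth~\cite{Knuth} surveys their early history.

Exact answers are available only for very small $n$. Codish, Cruz-Filipe, Ehlers, M\"uller and Schneider-Kamp~\cite{CCEMS} proved that $t_{17}=10$ and $t_{20}\le 11$, and Wang~\cite{Wang} recently showed that $t_{28}\le13$. Such networks are found by fixing a prefix, or \emph{filter}, and searching for a suffix that sorts its outputs. As discussed in~\cite{CCEMS}, a common heuristic is to prefer a filter with few distinct Boolean outputs.

The study of large $n$ has followed a separate path. Batcher~\cite{Batcher} showed that $t_n=O(\log^2n)$, and Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} that $t_n=O(\log n)$, with a notoriously large constant. Paterson~\cite{Paterson} brought the coefficient of $\log_2n$ below $6100$, and Chv\'atal~\cite{Chvatal}, implementing a later proposal of the three original authors, brought it to $1830$. Seiferas~\cite{Seiferas} simplified the construction further. To our knowledge, Chv\'atal's constant has not been improved. In the other direction, Kahale et al.~\cite{Kahale} proved that $t_n\ge(3.27-o(1))\log_2n$.

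In this paper we turn the heuristic of few outputs into an asymptotic construction, and prove that
\[
t_n\le 29\log_2n\qquad\text{and}\qquad s_n\le 14.5\,n\log_2n
\]
for all sufficiently large $n$.

Our first contribution concerns the back end. We show that any set of at most $e^K$ Boolean vectors, where $K\ge\log_2n$, can be sorted in $5.81\log_2n$ layers plus the cost of sorting $K^{O(1)}$ values. This strengthens a result of Leighton and Plaxton~\cite{LP}, who sorted almost all permutations in about $7.44\log_2n$ layers.

Our second contribution is an entropy inequality for a tournament in which players with the same history are paired at random. We show that one fixed choice of pairings reduces entropy at an exponential rate on every input. This is what lets us pass from random inputs to worst-case inputs.

A tournament runs out of pairs after $\log_2n$ layers. Our third contribution is a way to regroup the channels so that it can start again. The result is a filter of depth $23.1\log_2n$ with at most $\exp(n^\delta)$ outputs. The filter never has to return misplaced values to their correct positions, which is the delicate part of earlier constructions. It only has to gather them in a few places.

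The paper is organized as follows. Section~\ref{sec:back} fixes notation and analyzes Green filters. Section~\ref{sec:end} constructs the back end and Section~\ref{sec:front} the front end. Section~\ref{sec:main} joins them, and Section~\ref{sec:concl} concludes.

\section{Background on Sorting Networks}
\label{sec:back}

\subsection{Definitions and Classical Facts}

A \emph{comparator} on two channels outputs the minimum of their values on one channel and the maximum on the other. It is \emph{standard} if the minimum goes to the channel of smaller index. A \emph{comparator network} is a sequence of layers of disjoint comparators, and its \emph{depth} is the number of layers. We allow the channels to be reordered at no cost before and after every layer. A network of this kind that sorts all inputs can be untangled into a standard one of the same depth and size~\cite[Exercise~5.3.4.16]{Knuth}.

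By the zero-one principle~\cite{Knuth} it suffices to consider Boolean inputs, and we put $\outputs(C)=C(\{0,1\}^n)$. The \emph{weight} $|x|$ of $x\in\{0,1\}^n$ is its number of ones, and its \emph{density} is $|x|/n$. As in~\cite{CCEMS}, $x$ has \emph{window size} at most $M$ if $x=0^ay1^b$ for a word $y$ of length at most $M$. \emph{Blocks of size $B$} are the $n/B$ consecutive intervals of $B$ channels. We write $\log$ for $\log_2$. The sequence $t_n$ is non-decreasing, and $t_n\ge\log n$. Table~\ref{tab:bounds} collects the upper bounds.

\begin{table}[ht]
\centering
\begin{tabular}{l|rr}
\toprule
 & all inputs & almost all permutations\\
\midrule
Paterson~\cite{Paterson} & $6100$ & \\
Chv\'atal~\cite{Chvatal} & $1830$ & \\
Leighton and Plaxton~\cite{LP} & & $\approx7.44$\\
This paper & $\mathbf{29}$ & $\mathbf{5.81}$\\
\bottomrule
\end{tabular}
\caption{Coefficient of $\log_2n$ in asymptotic upper bounds on depth. New values are in bold.}
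\label{tab:bounds}
\end{table}

We use three classical facts~\cite{Batcher,CCEMS,Knuth}.
\begin{itemize}
\item A comparator network is monotone and preserves weight. Hence changing one input bit changes exactly one output bit.
\item Standard comparators preserve leading zeroes and trailing ones.
\item Two sorted lists of length $2^{j-1}$ can be merged by $j$ layers of standard comparators.
\end{itemize}
We also use a standard comparison of distributions. Let $y\in\{0,1\}^N$ have density $p$, let $\pi$ be a uniformly random permutation of the coordinates, and let $Z$ consist of $N$ independent bits of mean $p$. The most likely weight of $Z$ is $|y|$, so for every set $\mathcal E$,
\begin{equation}\label{eq:slice}
\Pr[\pi(y)\in\mathcal E]\le(N+1)\Pr[Z\in\mathcal E].
\end{equation}

\subsection{Green Filters on Random Inputs}

The \emph{Green filter}, or butterfly, of depth $\ell$ has $2^\ell$ channels, and its outputs are named by the words $w\in\{0,1\}^\ell$. For $\ell=0$ it is a single channel. For depth $\ell+1$, take two disjoint filters of depth $\ell$ and compare their two outputs named $w$, for each $w$. The minimum is named $w0$ and the maximum $w1$. If the inputs are independent bits of mean $p$, then output $w$ has mean $f_w(p)$, where the empty word has mean $p$ and
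\[
f_{w0}=f_w^2,\qquad f_{w1}=2f_w-f_w^2 .
\]
Every $f_w$ is an increasing bijection of $[0,1]$.

These polynomials were studied in~\cite{LP}. They also govern polar codes on the erasure channel, and we take from that setting~\cite{HAU} the use of a test function such as $(z(1-z))^{2/3}$. We include a proof of the estimate we need.

\begin{lemma}\label{lem:green}
There is an absolute constant $c\ge1$ such that, for all $\ell\ge0$, $p\in[0,1]$ and $\kappa\ge1$, at most $c\kappa(5/3)^\ell$ words $w\in\{0,1\}^\ell$ satisfy $e^{-\kappa}<f_w(p)<1-e^{-\kappa}$.
\end{lemma}
\begin{proof}
For $z\in[0,1]$ put $y=z(1-z)$ and $\varphi(z)=y^{2/3}$. With $a=z(1+z)$ and $b=(1-z)(2-z)$ we have
\[
\varphi(z^2)+\varphi(2z-z^2)=S\varphi(z),\qquad\text{where } S=a^{2/3}+b^{2/3}.
\]
We claim that $S<5/3$. Note that $ab=2y+y^2<1$, that $a^2+b^2=4-12y+2y^2$, and that $S^3-3(ab)^{2/3}S=a^2+b^2$. The function $x\mapsto x^3-3(ab)^{2/3}x$ increases for $x\ge1$. So it suffices to show that
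\[
4-12y+2y^2+5(ab)^{2/3}<125/27 .
\]
By the AM--GM inequality, $(ab)^{2/3}\le(2ab/t+t^2)/3$ for every $t>0$. For $t=1/2$, $2/3$ and $5/6$ this bounds the left side by, respectively,
\[
\tfrac{53}{12}+\tfrac43y+\tfrac{26}3y^2,\qquad
\tfrac{128}{27}-2y+7y^2,\qquad
\tfrac{557}{108}-4y+6y^2 .
\]
These convex functions are less than $4.625<125/27$ at both ends of $[0,0.09]$, $[0.09,0.2]$ and $[0.2,0.25]$, respectively. This proves the claim, and by compactness $S\le5/3-\varepsilon$ for some $\varepsilon>0$.

Now let $\psi(z)=1/\ln(1/y)\le1$, with $\psi(0)=\psi(1)=0$. As $y\to0$, the ratio $(\psi(z^2)+\psi(2z-z^2))/\psi(z)$ tends to $3/2$. It is therefore at most $5/3$ when $y\le y_0$, for some $y_0>0$. Choose $C$ with $C\varepsilon y_0^{2/3}\ge2$. Then $\Phi=\psi+C\varphi$ satisfies $\Phi(z^2)+\Phi(2z-z^2)\le\frac53\Phi(z)$ on all of $[0,1]$. Hence $\sum_w\Phi(f_w(p))\le(1+C)(5/3)^\ell$. Each word counted in the statement contributes at least $1/(\kappa+1)$ to this sum.
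\end{proof}

\section{The Back End: Sorting Few Vectors}
\label{sec:end}

In this section we sort an arbitrary set of vectors, given only a bound on its size. The outline is that of Leighton and Plaxton~\cite{LP}: apply Green filters in blocks, repair the unreliable channels, merge across the block boundaries, and repeat with smaller blocks. Our gain comes from the repair step, which treats channels of all degrees of reliability together.

\subsection{Ranges of Channels}

\begin{definition}
Let $Y\subseteq\{0,1\}^N$ contain all sorted vectors, and let $1\le a\le b\le N$ be integers. An output channel of a network has \emph{range} $[a,b]$ on $Y$ if, for every input $y\in Y$, it carries $0$ when $|y|<a$ and $1$ when $|y|\ge b$. The range has \emph{length} $b-a$, and it is \emph{undecided at $k$} if $a\le k<b$.
\end{definition}

\begin{lemma}\label{lem:ranges}
Suppose that every output channel of a network is assigned a range on $Y$, and that at most $r$ of these ranges are undecided at any $k$, for an integer $1\le r\le N$. Then $\lceil\log(N/r)\rceil$ further layers bring the window size of every output on $Y$ down to at most $10r$.
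\end{lemma}
\begin{proof}
Let $\alpha(k)$ and $\beta(k)$ count the ranges with $a\le k$ and with $b\le k$, respectively. Since $Y$ contains a vector of every weight,
\[
k-r\le\beta(k)\le k\le\alpha(k)\le k+r\qquad(0\le k\le N).
\]
A comparator on channels with ranges $[a,b]$ and $[a',b']$ produces channels with ranges $[\min(a,a'),\min(b,b')]$ and $[\max(a,a'),\max(b,b')]$. So further comparators change neither $\alpha$ and $\beta$ nor the number $\alpha(k)-\beta(k)$ of ranges undecided at $k$.

Call the intervals $(4rj,4r(j+1)]$ \emph{cells}. A cell inside $(0,N]$ contains at least $\beta(4r(j+1))-\alpha(4rj)\ge2r$ ranges. Call a range \emph{long} if its length exceeds $8r$. A long range contains the whole cell in which its midpoint lies, and is undecided at the left end of that cell. So at most $r$ long ranges have their midpoints in any one cell.

In one layer we can therefore compare every channel with a long range $[a,b]$ to a separate channel whose range $[a',b']$ lies in the cell of the midpoint. The new ranges $[a,b']$ and $[a',b]$ have length at most $(b-a)/2+4r$. If all lengths were at most $8r+\lambda$, they are now at most $8r+\lambda/2$. After $\lceil\log(N/r)\rceil$ such layers they are at most $9r$.

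Finally, order the channels by decreasing $a$. On an input of weight $k$, channels with $a>k$ carry $0$ and channels with $a\le k-9r$ carry $1$. There are $\alpha(k)-\alpha(k-9r)\le10r$ channels in between.
\end{proof}

\begin{lemma}\label{lem:window}
Let $N=2^\ell$, let $K\ge\ell\ge1$, and let $Y\subseteq\{0,1\}^N$ satisfy $\ln|Y|\le K$. Let $M$ be a power of two with $96cK(5/3)^\ell\le M\le N$. Then some network of depth at most $\ell+\log(N/M)+4$ maps every vector of $Y$ to one of window size at most $M$.
\end{lemma}
\begin{proof}
Add the sorted vectors to $Y$ and put $\kappa=6K$. Apply a random permutation and then a Green filter. Let $a_w$ be the least $k$ with $f_w(k/N)>e^{-\kappa}$, and $b_w$ the least $k$ with $f_w(k/N)\ge1-e^{-\kappa}$. By~\eqref{eq:slice}, the probability that some output $w$ fails to have range $[a_w,b_w]$ is at most $(e^K+N+1)N(N+1)e^{-\kappa}<1$. Fix a permutation for which none fails. By Lemma~\ref{lem:green}, we may apply Lemma~\ref{lem:ranges} with $r=M/16$.
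\end{proof}

\subsection{Shrinking the Window}

\begin{theorem}\label{thm:back}
Let $n$ be a sufficiently large power of two, let $K\ge\log n$ be an integer, and let $X\subseteq\{0,1\}^n$ satisfy $\ln|X|\le K$. Then some network of depth at most $5.81\log n+2t_{K^{2000}}$ sorts every vector of $X$.
\end{theorem}
\begin{proof}
We may assume that $n>K^{2000}$. Put $\ell_0=\log n$, $\ell_{i+1}=\lfloor0.7375\,\ell_i\rfloor$ and $N_i=2^{\ell_i}$. We perform rounds $i=0,1,\dots$ as long as $N_i>K^{2000}$, and show that all window sizes are at most $N_{i+1}/4$ after round $i$.

In round $i$, use blocks of size $N_i$ and put $M=N_{i+1}/16$. The set $Y$ of all possible current contents of a block satisfies $\ln|Y|\le2K$. Since $0.7375-\log(5/3)>0.00053$, we have $M(5/3)^{-\ell_i}\ge K^{1.06}/32\ge192cK$ for large $n$. The round has two steps.
\begin{enumerate}
\item Apply the network of Lemma~\ref{lem:window} in every block.
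\item At each boundary between blocks, write the two adjoining half-blocks in rows of length $M$. In each of the $M$ columns, apply a standard network merging the two halves. This takes $\log(N_i/M)$ layers.
\end{enumerate}

Suppose that the window lay inside one block, as it does for $i=0$. Then the first step reduces its size to at most $M$, and the second does not increase it.

Otherwise the window had size at most $N_i/4$ and crossed one boundary. The block before this boundary has at most $N_i/4$ ones, and after the first step its window size is at most $M\le N_i/4$. So its first half consists of zeroes. Likewise the second half of the next block consists of ones. Each of the two half-blocks in between has window size at most $M$, so its columns are sorted and their weights differ by at most $2$. After merging, the full columns are sorted and their weights differ by at most $4$. The window is then confined to four rows, and $4M=N_{i+1}/4$.

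There are $O(\log\log n)$ rounds, and their total depth is at most
\[
\sum_i\bigl(\ell_i+2(\ell_i-\ell_{i+1})+12\bigr)\le\Bigl(\frac1{0.2625}+2\Bigr)\log n+O(\log\log n)\le5.81\log n .
\]
At the end, the windows have size at most $N_i/4$ for some $N_i\le K^{2000}$. Sorting the blocks of size $N_i$ and merging the two half-blocks at every boundary finishes the job in $t_{N_i}+\log N_i\le2t_{K^{2000}}$ layers.
\end{proof}

\begin{corollary}
For every fixed positive integer $d$ and every power of two $n$, some network of depth $5.81\log n+O((\log\log n)^2)$ sorts all but a fraction $n^{-d}$ of the permutations of $n$ values.
\end{corollary}
\begin{proof}
Let $n$ be large. There are at most $e^{n^2}$ networks of depth at most $6\log n$. One that fails on more than a fraction $n^{-d}$ of the permutations sorts $n^{d+3}$ independent random ones with probability at most $e^{-n^3}$. So there is a sample of $n^{d+3}$ permutations that no such network sorts. Apply Theorem~\ref{thm:back} to the Boolean vectors obtained by thresholding the sample. Here $K=O(\log n)$, and $t_{K^{2000}}=O((\log\log n)^2)$ by Batcher's bound.
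\end{proof}

\section{The Front End: Filters with Few Outputs}
\label{sec:front}

By Theorem~\ref{thm:back}, it remains to find a shallow filter with few outputs. Its main ingredient is the following relative of the Green filter.

\begin{definition}
Let $\ell\ge1$ and let $2^\ell$ divide $N$. A \emph{tournament} of depth $\ell$ on $N$ channels maintains groups of channels named by binary words. Initially all channels form one group, named by the empty word. Each layer places comparators along a perfect matching of every current group $v$. The minima form group $v0$ and the maxima form group $v1$. In a \emph{random tournament}, each matching is chosen uniformly and independently.
\end{definition}

We write $\operatorname{len}v$ for the length of a word, so group $v$ has $N_v=N2^{-\operatorname{len}v}$ channels.

\subsection{Tournaments Lose Entropy}

Let $h(p)=-p\ln p-(1-p)\ln(1-p)$. If group $v$ has density $p_v$ on some input, we call $H_v=N_vh(p_v)$ its \emph{entropy}. At most $e^{H_v}$ contents of the group have this density.

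A layer fails to reduce the total entropy when the bits it compares are strongly correlated. Such correlation is improbable under a random matching, and there are too few inputs for any of them to sustain it over many layers. We start with the trade-off for one comparator. Mutual information is measured with natural logarithms.

\begin{lemma}\label{lem:local}
Consider two random bits, each of mean $p$, with mutual information $I$. Let $q_0$ and $q_1=2p-q_0$ be the means of their minimum and maximum, and let $\Delta=2h(p)-h(q_0)-h(q_1)$. There are $\lambda_0,\lambda_1\ge0$ with $\lambda_0+\lambda_1\le1$ such that
\[
0.58\,\Delta+0.42\,I\ge\lambda_0h(q_0)+\lambda_1h(q_1)
\qquad\text{and}\qquad
(1+\lambda_0)^{-9}+(1+\lambda_1)^{-9}\le\tfrac54 .
\]
\end{lemma}
\begin{proof}
Since $1.054^9>8/5$ and $(7/6)^9>4$, the pairs $(0.054,0.054)$ and $(1/6,0)$ both satisfy the second inequality. By symmetry assume that $p\le1/2$. The case $p=0$ is trivial.

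\emph{Case $1/6\le p\le1/2$.} Put $V=p(1-p)$ and $d=p-q_0$. The function $-h''(x)=1/(x(1-x))$ is convex, so Taylor's formula gives $\Delta\ge d^2/V$. Conditioned on the first bit, the second has mean $p+(V-d)/p$ or $p-(V-d)/(1-p)$. Pinsker's inequality for these two conditional distributions gives $I\ge2(V-d)^2/V$. By the Cauchy--Schwarz inequality,
\[
0.634\,\Delta+0.42\,I\ge\frac{0.634\,d^2+0.84\,(V-d)^2}{V}\ge\frac{V}{1/0.634+1/0.84}\ge0.36\,V .
\]
The ratio $h(p)/V=\sum_{i\ge0}(p^i+(1-p)^i)/(i+1)$ decreases on $(0,1/2]$, and is less than $3.25$ at $p=1/6$. So $0.36\,V\ge0.108\,h(p)$. Subtracting $0.054\,\Delta$ from both sides proves the claim with $\lambda_0=\lambda_1=0.054$.

\emph{Case $0<p<1/6$.} Write $q_0=zp$, with $0\le z\le1$. We use the elementary inequality
\begin{equation}\label{eq:tangent}
a\ln(a/b)\ge a\ln t+a-tb\qquad(a\ge0,\ b,t>0).
\end{equation}
The term $-(1-x)\ln(1-x)$ of $h(x)$ is concave, so its contribution to $\Delta$ is non-negative. Using~\eqref{eq:tangent} with $b=1$ and $t=1/2,\,3/2$, we get
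\[
\Delta/p\ge z\ln z+(2-z)\ln(2-z)\ge2\ln\tfrac32-z\ln3 .
\]
Next, $I$ is the sum of $a\ln(a/b)$ over the four outcomes, where $a$ is the probability of the outcome and $b$ is the product of the marginals. Take $t=1/(2p)$ for the outcome $11$, $t=1/2$ for $01$ and $10$, and $t=1$ for $00$. This gives
\[
I/p\ge z\ln(2/p)+\tfrac12-2\ln2 .
\]
Finally, $h(q_0)\le q_0\ln(1/q_0)+q_0$, so~\eqref{eq:tangent} with $b=1$ and $t=p/2$ gives $h(q_0)/p\le z\ln(2/p)+\frac12$. As $\ln(2/p)>\ln12$, we conclude that
\begin{align*}
\frac{0.58\,\Delta+0.42\,I-h(q_0)/6}{p}
&\ge1.16\ln\tfrac32+0.42\bigl(\tfrac12-2\ln2\bigr)-\tfrac1{12}\\
&\qquad+z\bigl((0.42-\tfrac16)\ln12-0.58\ln3\bigr)\\
&\ge0.014-0.008z>0 .
\end{align*}
So we may take $(\lambda_0,\lambda_1)=(1/6,0)$.
\end{proof}

\begin{lemma}\label{lem:entropy}
Let $\ell\ge1$ and let $2^\ell$ divide $N$. There is a tournament of depth $\ell$ on $N$ channels such that, on every input, with $p$ denoting its density,
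\[
\sum_{w\in\{0,1\}^\ell}H_w\le2N\Bigl(\frac58\Bigr)^{\ell/10}\Bigl(h(p)+\frac{2\cdot8^\ell\ln(N+1)}N\Bigr)^{9/10}.
\]
\end{lemma}
\begin{proof}
Fix the contents of a group $v$ with $\operatorname{len}v<\ell$, and its matching. Choose a matched pair uniformly and read its two bits in random order. Let $Q$ be their joint distribution, let $I$ be their mutual information, and put $I_v=N_vI/2$. The Shannon entropy of $Q$ is $2h(p_v)-I$.

A random matching can be obtained by shuffling the contents and pairing consecutive bits. The shuffled string is uniform among at least $e^{H_v}/(N+1)$ strings. A string that yields $Q$ has probability exactly $e^{-(H_v-I_v)}$ under the product distribution $Q^{N_v/2}$, so at most $e^{H_v-I_v}$ strings do. Thus $Q$ occurs with probability at most $(N+1)e^{-I_v}$. There are at most $N+1$ possibilities for $Q$, whence $\mathbb E\,e^{I_v}\le(N+1)^2$.

Let $J_v$ be the sum of $I_u$ over all words $u$ of length less than $\ell$ that begin with $v$, including $v$ itself. For any fixed contents $y$ of group $v$, exposing the matchings in order gives $\mathbb E\,e^{J_v(y)}\le(N+1)^{2(2^\ell-1)}$. Also $\sum_ye^{-H_v(y)}\le N+1$, and there are fewer than $N$ choices of $v$. Hence
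\[
\mathbb E\sum_v\sum_ye^{J_v(y)-H_v(y)}\le e^\sigma,\qquad\text{where }\sigma=2^{\ell+1}\ln(N+1).
\]
We can therefore fix a tournament in which
\begin{equation}\label{eq:budget}
J_v\le H_v+\sigma\qquad\text{for every group $v$ and every input,}
\end{equation}
where $J_v=0$ for the final groups.

The rest is an iteration in the style of the John--Nirenberg inequality. Fix an input and put $U_v=0.58\,H_v+0.42\,J_v$. By~\eqref{eq:budget}, $H_v\ge U_v-\sigma$. For $\operatorname{len}v<\ell$, Lemma~\ref{lem:local} supplies numbers $\lambda_{v0},\lambda_{v1}$ with
\[
U_v-U_{v0}-U_{v1}=\tfrac{N_v}2(0.58\,\Delta+0.42\,I)\ge\lambda_{v0}H_{v0}+\lambda_{v1}H_{v1}.
\]
It follows that $(1+\lambda_{v0})U_{v0}+(1+\lambda_{v1})U_{v1}\le U_v+\sigma$. Let $\mu_v\le2^{\operatorname{len}v}$ be the product of $1+\lambda_u$ over the non-empty prefixes $u$ of $v$. Multiply the last inequality by $\mu_v$ and sum over $v$. With $w$ ranging over $\{0,1\}^\ell$, we obtain
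\[
0.58\sum_w\mu_wH_w\le Nh(p)+4^\ell\sigma .
\]
Lemma~\ref{lem:local} also gives $\sum_w\mu_w^{-9}\le(5/4)^\ell$. Since $H_w\le N2^{-\ell}$, H\"older's inequality yields
\[
\sum_wH_w\le(N2^{-\ell})^{1/10}\sum_wH_w^{9/10}
\le(N2^{-\ell})^{1/10}\Bigl(\sum_w\mu_wH_w\Bigr)^{9/10}\Bigl(\sum_w\mu_w^{-9}\Bigr)^{1/10},
\]
and the stated bound follows.
\end{proof}

\subsection{Tournaments on Sparse Inputs}

We also need a bound without an additive error term, for inputs that are almost constant.

\begin{lemma}\label{lem:sparse}
Let $\ell\ge1$, let $2^\ell$ divide $N$, and put $\theta=33/65$. There is a tournament of depth $\ell$ on $N$ channels with the following property. On every input with $k\le2^{-200\ell}N$ ones, and for every $j$, at most $3\theta^jk$ ones end in groups whose names contain exactly $j$ zeroes. The same holds with zeroes and ones interchanged throughout.
\end{lemma}
\begin{proof}
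A \emph{path} starts at an input channel of some layer and runs to the end of the tournament, leaving each comparator by a prescribed output. A \emph{meeting} of a set of paths is a comparator both of whose inputs lie on these paths. We first find a tournament in which any $k\le2^{-200\ell}N$ paths with distinct starting points have at most $33k/32$ meetings.

There are at most $(eN\ell/k)^k2^{k\ell}$ ways to prescribe the paths. Fix one. In each layer of a random tournament, expose the partners of the occupied channels one at a time, and then the rest of the layer. At most $k\ell$ exposures concern occupied channels. Each creates a meeting with conditional probability at most $k/(2^{1-\ell}N-2k)\le2^\ell k/N$. So the probability of more than $33k/32$ meetings is at most $2^{k\ell}(2^\ell k/N)^{33/32}$. The total failure probability is at most
\[
\sum_{1\le k\le2^{-200\ell}N}\bigl(2^{5\ell}(k/N)^{1/32}\bigr)^k\le\sum_{k\ge1}2^{-5k/4}<1 .
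\]

Fix such a tournament and follow the $k$ ones of an input as tokens, breaking ties arbitrarily. A token \emph{loses} when it leaves a comparator as the minimum. Its number of losses is the number of zeroes in the name of its group. It can lose only to another token, which lies in the same group and so has lost equally often.

Let $m_j$ be the number of tokens that lose at least $j$ times, and put $S_j=\sum_{i\ge j}m_i$. Consider the paths of these $m_j$ tokens from just after their $j$th loss, or from the start if $j=0$. Each of their $S_{j+1}$ later losses is a different meeting of these paths. Hence $S_{j+1}\le\frac{33}{32}m_j=\frac{33}{32}(S_j-S_{j+1})$, that is, $S_{j+1}\le\theta S_j$. Since $S_0=k+S_1\le3k$, we get $m_j\le3\theta^jk$. The argument for zeroes is symmetric.
\end{proof}

\subsection{Descriptions and Three Operations}

Our filter keeps its outputs close to vectors that are constant on a few long intervals. The next definition measures how close.

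\begin{definition}
Let $B\le n$ be powers of two. A \emph{$B$-description} of $x\in\{0,1\}^n$ consists of a non-empty set of \emph{marked} blocks of size $B$, and a \emph{color} in $\{0,1\}$ for each unmarked block, such that adjacent unmarked blocks have the same color. An \emph{error} is a channel of an unmarked block whose value differs from the color of that block. The \emph{distance} of an unmarked block, and of its errors, is the least absolute difference between its index and that of a marked block. The \emph{cost} of the description is the sum of the square roots of the distances of all errors.
\end{definition}

Distances are at least $1$, so the cost bounds the number of errors. From now on $\tO$ hides factors $(\log n)^{O(1)}$, uniformly over the vectors under consideration.

We use three operations. The first reduces the number of vectors.

\begin{lemma}[Compression]\label{lem:compress}
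Suppose that every vector of $X\subseteq\{0,1\}^n$ has a $B$-description with $\tO(1)$ marked blocks and cost $\tO(B)$. Then $\ln|X|=\tO(B)$. If moreover $R$ is a positive multiple of $4$ and $B\ge2^{50R}$, then some network $C$ of depth $14.75R$ preserves these descriptions and their costs, and satisfies $\ln|C(X)|=\tO(2^{-R}B)$.
\end{lemma}
\begin{proof}
Let $m=\tO(1)$ and $W=\tO(B)$ bound the number of marked blocks and the cost. There are $\exp(\tO(1))$ choices of marks and colors. A vector is determined by these, the contents of its marked blocks, and the positions of its errors. This proves the first claim.

Let $C$ apply the tournament of Lemma~\ref{lem:entropy}, with $\ell=14.75R$, in every block. It preserves the weight of every block, and hence the descriptions and their costs. Since $1.475\log(8/5)>1$, we have $(5/8)^{\ell/10}\le2^{-R}$.

Call a block \emph{near} if it is marked or has distance at most $4^R$. There are at most $3m4^R$ near blocks, and the other blocks contain at most $2^{-R}W$ errors. Specify the marks, the colors, the output positions of those errors, and the weights of all final groups in the near blocks. The logarithm of the number of choices is $\tO(2^{-R}B+4^R2^\ell)=\tO(2^{-R}B)$.

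For each choice that occurs, the logarithm of the number of compatible outputs is at most the total entropy of the final groups in the near blocks. If $p_i$ is the density of block $i$, this is at most
\[
2^{1-R}B\sum_{i\text{ near}}\Bigl(h(p_i)^{9/10}+\bigl(2\cdot8^\ell\ln(B+1)/B\bigr)^{9/10}\Bigr).
\]
It remains to show that the sum is $\tO(1)$. Since $8^\ell/B\le2^{-5R}$, the second terms add up to $\tO(1)$. The first terms of the marked blocks add up to at most $m$. An unmarked block with $k_i$ errors and distance $d_i$ has $h(p_i)\le(k_i/B)\ln(eB)$. At most $2m$ blocks have any given distance, so by H\"older's inequality
\[
\sum_i(k_i/B)^{9/10}\le\Bigl(\sum_i\frac{k_i\sqrt{d_i}}B\Bigr)^{9/10}\Bigl(2m\sum_{d\ge1}d^{-9/2}\Bigr)^{1/10}=\tO(1).\qedhere
\]
\end{proof}

The second operation exploits the small number of vectors to pass to smaller blocks.

\begin{lemma}[Refinement]\label{lem:refine}
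Suppose that $\ln|X|\le K$ and that every vector of $X\subseteq\{0,1\}^n$ has a $B$-description with at most $m$ marked blocks and cost at most $W$. Let $2^\ell$ and $g$ divide $B$. There is a network of depth $\ell$ whose outputs on $X$ have $(B/g)$-descriptions with at most $3m$ marked blocks, at most $W+mF$ errors, and cost at most $\sqrt g\,(W+mF)$, where
\[
F=O\Bigl((5/6)^\ell B\log n+\sqrt{B(K+\log n)}\Bigr).
\]
\end{lemma}
\begin{proof}
On $B$ channels, apply a permutation and then $B/2^\ell$ disjoint Green filters of depth $\ell$. Order the outputs by decreasing $f_w^{-1}(1/2)$. For $p\in[0,1]$, the vector $z_p$ that has ones exactly where $f_w(p)\ge1/2$ is then sorted.

On independent input bits of mean $p$, the expected Hamming distance between the output and $z_p$ is
\[
2^{-\ell}B\sum_w\min\bigl(f_w(p),1-f_w(p)\bigr)\le1+c\,(5/6)^\ell B\ln(en),
\]
by Lemma~\ref{lem:green} with $\kappa=\ln(en)$. Changing one input bit changes this distance by at most one. By the bounded differences inequality~\cite{McDiarmid}, the distance exceeds its mean by $t$ with probability at most $\exp(-2t^2/B)$. Take $t=\sqrt{B(K+2\ln(n+1))}$. At most $ne^K$ vectors occur as contents of a block. By~\eqref{eq:slice} and a union bound, some permutation brings all of them within distance $F$ of sorted vectors. Apply the resulting network in every block.

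Split each block into $g$ new blocks. Those inside an unmarked block inherit its color. In a marked block, choose a sorted vector within distance $F$ of its output. Mark the first new block, the last one, and the one containing the first $1$ of that sorted vector, if there is one. Color the others according to the sorted vector. This creates at most $mF$ new errors, each of distance at most $g$. The errors of an old unmarked block of distance $d$ now have distance at most $gd$.
\end{proof}

The third operation brings the cost back down. As in~\cite{AKS,Paterson}, misplaced values collect on a small fraction of the channels of each block. Placing these channels side by side shortens their distances.

\begin{lemma}[Gathering]\label{lem:gather}
Let $\ell\ge1$ and let $2^\ell$ divide $B$. There is a network of depth $\ell$ on $n$ channels with the following property. If the input has a $B$-description with $m$ marked blocks, $E\le2^{-200\ell}B$ errors and cost $W$, then the output has a $B$-description with at most $7(\ell+1)m$ marked blocks, at most $E$ errors, and cost at most $3(\ell+1)2^{-\ell/3}W$.
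\end{lemma}
\begin{proof}
Apply the tournament of Lemma~\ref{lem:sparse} in every block. For $0\le j\le\ell$, the \emph{$j$-segment} of a block is the union of its final groups whose names contain exactly $j$ zeroes. It has $\tau_jB$ channels, where $\tau_j=\binom\ell j2^{-\ell}$. \emph{Lane $j$} is the concatenation of all $j$-segments, in the order of their blocks. Reorder the channels by listing the lanes one after another, and cut the result into new blocks of size $B$.

Call a new block \emph{special} if it meets a segment of an old marked block or contains the first channel of a lane. Mark the special blocks and their neighbors. Each lane accounts for at most $4m+3\le7m$ marks. A run of consecutive unmarked new blocks lies in one lane and meets only segments of consecutive unmarked old blocks. These have a common color, which we give to the run. Every error of the new description is then a bit that came from an old unmarked block and differs from its color. So there are at most $E$ errors.

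Consider such an error in lane $j$, coming from an old block of distance $d$. It lies within $d\tau_jB$ positions of a segment of an old marked block, and hence within $\lceil d\tau_j\rceil$ blocks of a special block. The neighbors of that block are marked, so the new distance is at most $\lceil d\tau_j\rceil-1\le d\tau_j$.

By Lemma~\ref{lem:sparse} and the Cauchy--Schwarz inequality, an old block of color $0$ with $k$ errors and distance $d$ contributes at most
\[
3k\sqrt d\sum_j\theta^j\sqrt{\tau_j}\le3k\sqrt d\,\sqrt{\ell+1}\Bigl(\frac{1+\theta^2}2\Bigr)^{\ell/2}
\]
to the new cost. The same holds for color $1$, because $\tau_j=\tau_{\ell-j}$. Since $(1+\theta^2)/2<0.629<2^{-2/3}$, summing over the old blocks completes the proof.
\end{proof}

\subsection{Assembling the Filter}

\begin{theorem}\label{thm:front}
For every $\delta>0$ and every sufficiently large power of two $n$, there is a network $P$ on $n$ channels of depth at most $23.1\log n$ such that $|\outputs(P)|\le\exp(n^\delta)$.
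\end{theorem}
\begin{proof}
Fix a multiple $D>201$ of $100$ so large that
\[
\frac{23.06D+14.75}{D-201}\le23.1\qquad\text{and}\qquad\frac{100}{D^2}<\delta .
\]
Put
\[
u=\lfloor D^{-4}\log n\rfloor,\qquad r=Du,\qquad R=(D+1)r,\qquad g=2^{r-201u}.
\]
The number of operations that we apply will be bounded in terms of $D$. The constants and exponents in $\tO$ may therefore grow with each operation, and still depend on $D$ only. For large $n$, the number $2^u=n^{\Omega(1)}$ exceeds all the hidden factors.

Let $X$ always denote the set of outputs of the network built so far. Appending layers never increases $|X|$. Say that $X$ is \emph{good at scale $B$} if each of its vectors has a $B$-description with $\tO(1)$ marked blocks and cost $\tO(2^{-r}B)$. Initially $X=\{0,1\}^n$ is good at scale $n$, with the only block marked.

\emph{A round.} Suppose that $X$ is good at a scale $B\ge2^{4r}$ and that $\ln|X|=\tO(2^{-2r}B)$. Apply Lemma~\ref{lem:refine} with $\ell=3.81r$, and put $B'=B/g$. Since $3.81\log(6/5)>1$,
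\[
F=\tO(2^{-r}B)=\tO(2^{-201u}B').
\]
The new $B'$-descriptions thus have $\tO(1)$ marked blocks, at most $2^{-200u}B'$ errors, and cost $\tO(2^{r/2}B')$. Now apply Lemma~\ref{lem:gather} with $\ell=u$, a total of $4.5D$ times. This is allowed, as the number of errors does not grow, and it multiplies the cost by $\tO(2^{-3r/2})$. So after $3.81r+4.5r=8.31r$ layers, $X$ is good at scale $B/g$.

\emph{A phase.} Suppose that $X$ is good at a scale $B\ge2^{50R}$. After $14.75R$ layers from Lemma~\ref{lem:compress}, it is still good at this scale, and $\ln|X|=\tO(2^{-R}B)$. We can now perform $D$ rounds. Indeed, each of them starts at a scale $B_i\ge2^{-(D-1)r}B\ge2^{4r}$, and so $2^{-R}B\le2^{-2r}B_i$. The phase has depth
\[
14.75R+8.31Dr=(23.06D+14.75)Du,
\]
and it lowers $\log B$ by $D\log g=(D-201)Du$.

Starting from $B=n$, perform phases as long as $B\ge2^{50R}$. There are $O(D^2)$ of them. Each spends at most $23.1$ layers per unit decrease of $\log B$, so the total depth is at most $23.1\log n$. At the end $B<2^{50R}\le n^{100/D^2}$. The first part of Lemma~\ref{lem:compress} then gives $\ln|X|=\tO(B)\le n^\delta$.
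\end{proof}

\section{Depth $29\log_2 n$ Suffices for Sorting $n$ Inputs}
\label{sec:main}

We now attach the back end to the filter. The small sorting networks required by the back end are supplied by recursion.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$, there is a sorting network on $n$ channels with at most $29\log_2n$ layers and at most $14.5\,n\log_2n$ comparators.
\end{theorem}
\begin{proof}
Let $T(L)=t_{2^L}$. For $n=2^L$ with $L$ large, take the filter $P$ of Theorem~\ref{thm:front} with $\delta=10^{-7}$. Follow it by the network of Theorem~\ref{thm:back} for $X=\outputs(P)$ and $K=\lceil n^\delta\rceil$. The result sorts every Boolean input. Since $K^{2000}\le2^{\lfloor L/1000\rfloor}$, we obtain
\[
T(L)\le28.91\,L+2\,T(\lfloor L/1000\rfloor)
\]
for all large $L$. By induction $T(L)=O(L)$, so $\gamma=\limsup T(L)/L$ is finite. The recurrence gives $\gamma\le28.91+0.002\gamma$, and hence $\gamma<28.97$. For arbitrary $n$ use $t_n\le T(\lceil\log n\rceil)$. Finally, a layer contains at most $n/2$ comparators.
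\end{proof}

\section{Conclusions}
\label{sec:concl}

We have given a new proof that sorting networks of logarithmic depth exist, and reduced the leading constant from $1830$ to $29$. This is within a factor of $9$ of the lower bound in~\cite{Kahale}. The proof also gives an asymptotic justification for judging filters by their number of outputs: by Theorems~\ref{thm:back} and~\ref{thm:main}, every filter on $n=2^L$ channels with $\exp(n^{o(1)})$ outputs extends to a sorting network with $(5.81+o(1))\log n$ more layers.

The result is purely asymptotic. The matchings and permutations come from the probabilistic method, and our parameters require $n$ to be far larger than the threshold $2^{78}$ of Chv\'atal's bound. It gives no new networks of practical size.

Of the total constant, $14.75$ is spent on compression, $3.81$ on refinement, $4.5$ on gathering and $5.81$ on the back end. The first three operations use very similar layers, and letting one layer serve several of them is a natural route to a smaller constant.

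\end{document}
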